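# Inverse radiative transfer in two dimensions without a smallness assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary albedo operator of a bounded convex planar domain determines any bounded absorption coefficient and any bounded scattering kernel up to gauge, with a two-sided Lipschitz estimate. Earlier theorems for general kernels required the kernel to be small. More generally, on a non-trapping surface with strictly convex boundary, uniqueness up to gauge holds if and only if no two interior points are conjugate.

## 1. Introduction

### 1.1. The problem and earlier results

The stationary transport equation on a Riemannian manifold $(M,g)$ is
$$
Xu(x,v)+a(x,v)u(x,v)=\int_{S_xM}k(x,v',v)\,u(x,v')\,dv'. \tag{1}
$$
Here $X$ generates the geodesic flow on the unit tangent bundle $SM$; in a Euclidean domain, $X=v\cdot\nabla_x$. The inverse problem is to determine $a$ and $k$ from the albedo operator, which maps incoming to outgoing boundary values.

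In dimension $n\ge3$, singly scattered particles contribute a singular measure to the kernel of the albedo operator, and $k$ can be read off from it. Choulli and Stefanov [CS] proved uniqueness in this way when $a=a(x)$. Stefanov and Tamasan [ST] showed that for general $a$ the pair $(a,k)$ is determined exactly up to the gauge transformations
$$
\tilde a=a-X\psi,\qquad \tilde k(x,v',v)=e^{\psi(x,v)-\psi(x,v')}k(x,v',v), \tag{2}
$$
where $\psi,X\psi\in L^\infty(SM)$ and $\psi$ vanishes on the boundary. Stability was proved in [BJ, MST2, MST3].

In dimension two this method fails, because single and multiple scattering both contribute integrable functions. The problem is also formally determined: $k$ and the data each depend on four variables. To my knowledge, the best previous results are the following.

- Kernels of special form (isotropic, weakly anisotropic, or independent of $x$) are treated in [B, T1, T2].
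- For general $k$, Stefanov and Uhlmann [SU1] proved uniqueness and stability in planar domains when $a=a(x)$ and $k$ is sufficiently small.
- McDowall [Mc] obtained a uniqueness theorem for small $k$ on simple surfaces, including recovery of the metric.
- McDowall, Stefanov and Tamasan [MST1, MST2, MST3] proved uniqueness and stability up to gauge. In dimension two they also assume that $k$ is small.

As noted in [ST], the smallness required is more restrictive than what the direct problem needs. We remove it, and we determine exactly which non-trapping, strictly convex surfaces have the uniqueness property.

### 1.2. Setting

Throughout, $(M,g)$ is a smooth, compact, connected, oriented, non-trapping surface with strictly convex boundary. Its interior is $M^\circ$. Put $S^2M=\{(x,v',v):v',v\in S_xM\}$, with measure $dx\,dv'\,dv$.

Let $\Gamma$ be the set of strictly inward unit vectors at $\partial M$. It carries the finite measure $d\gamma=|\langle \nu,v\rangle|\,ds\,dv$, where $\nu$ is the unit normal. We identify $\Gamma$ with the set of oriented maximal geodesics $\gamma:[0,\tau_\gamma]\to M$. The lengths $\tau_\gamma$ are bounded.

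For $z=(x,v)\in SM^\circ$, let $[z]=[x,v]\in\Gamma$ be the geodesic through $z$. For a function $u$ on $SM$ write
$$
u(\gamma,t)=u(\gamma(t),\dot\gamma(t)),\quad u_-(\gamma)=u(\gamma,0),\quad u_+(\gamma)=u(\gamma,\tau_\gamma),\quad Iu(\gamma)=\int_0^{\tau_\gamma}u(\gamma,t)\,dt.
$$
For a function $f$ on $S^2M$ write
$$
Lf(\gamma)=\int_0^{\tau_\gamma}\int_{S_{\gamma(t)}M}f(\gamma(t),\dot\gamma(t),v)\,dv\,dt .
$$
Santaló's formula gives
$$
\int_{SM}u=\int_\Gamma Iu\,d\gamma,\qquad \int_{S^2M}f=\int_\Gamma Lf\,d\gamma. \tag{3}
$$

A *medium* is a pair of real functions $(a,k)\in L^\infty(SM)\times L^\infty(S^2M)$. A *solution* is a function $u\in L^1(SM)$ that is absolutely continuous along almost every geodesic, satisfies (1) almost everywhere, and has $u_\pm\in L^1(\Gamma)$. The *Cauchy data* of the medium form the space
$$
\mathcal C=\{(u_-,u_+):u\text{ is a solution}\},\qquad \|(u_-,u_+)\|=\|u_-\|_1+\|u_+\|_1 .
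$$
When the direct problem is well posed, $\mathcal C$ is the graph of a bounded operator $\mathcal A$ on $L^1(\Gamma)$, the albedo operator. We do not need to assume this. For two media put
$$
\delta=\sup\{\operatorname{dist}(c,\tilde{\mathcal C}):c\in\mathcal C,\ \|c\|\le1\}.
$$
If both albedo operators exist, then $\delta\le\|\mathcal A-\tilde{\mathcal A}\|_{L^1\to L^1}$.

We use the gauge transformation of [ST], normalized on the incoming boundary only, to eliminate the absorption. Set
$$
w(\gamma,t)=\int_0^ta(\gamma,s)\,ds,\qquad q(x,v',v)=e^{w(x,v)-w(x,v')}k(x,v',v). \tag{4}
$$
Then $u$ solves (1) if and only if $U=e^wu$ solves
$$
XU=QU,\qquad QU(x,v):=\int_{S_xM}q(x,v',v)U(x,v')\,dv', \tag{5}
$$
and $(u_-,u_+)=(U_-,e^{-Ia}U_+)$.

The pair $(Ia,q)$ is a complete gauge invariant. Indeed, (2) gives $\tilde w=w-\psi$, hence $I\tilde a=Ia$ and $\tilde q=q$. Conversely, these two equalities give (2) with $\psi=w-\tilde w$. Therefore
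$$
\Delta=\|Ia-I\tilde a\|_{L^\infty(\Gamma)}+\big\|L|q-\tilde q|\big\|_{L^\infty(\Gamma)}
$$
is a distance between gauge classes. By (3), it controls $\|q-\tilde q\|_{L^1(S^2M)}$.

### 1.3. Results

Consider the condition

**(NC)** No $\gamma\in\Gamma$ has conjugate times $0<t_1<t_2<\tau_\gamma$.

It holds on every simple surface, that is, whenever $M$ has no conjugate points at all.

**Theorem 1.** *Assume (NC). For every $N>0$ there is $C=C(M,g,N)$ such that any two media with coefficients bounded in absolute value by $N$ satisfy*
$$
C^{-1}\delta\le\Delta\le C\delta .
$$
*In particular, two media have the same Cauchy data if and only if they are gauge equivalent. If the albedo operators exist, then $\Delta\le C\|\mathcal A-\tilde{\mathcal A}\|_{L^1\to L^1}$.*

Theorem 1 also holds for any bounded convex domain $\Omega\subset\mathbb R^2$, with $\Gamma$ the set of oriented lines meeting $\Omega$. To see this, extend the coefficients by zero to a disc containing $\Omega$. Solutions are constant along lines outside $\Omega$, so the extension changes neither $\delta$ nor $\Delta$.

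**Theorem 2.** *Assume that (NC) fails. For every $a\in C^\infty(SM)$ there are arbitrarily small, smooth, nonnegative kernels $k_1,k_2$, supported over $M^\circ$, such that $(a,k_1)$ and $(a,k_2)$ have the same albedo operator and are not gauge equivalent.*

**Corollary 3.** *Suppose that two media on a simple surface, or on a bounded convex planar domain, have the same Cauchy data.*

1. *If $a$ and $\tilde a$ depend only on $x$, then $(a,k)=(\tilde a,\tilde k)$.*
2. *If $k$ and $\tilde k$ are positive and symmetric in $(v',v)$, then $k=\tilde k$. If in addition $a$ and $\tilde a$ are even in $v$, then $a=\tilde a$.*

**Corollary 4.** *Let $g,\tilde g$ be simple metrics on $M$ that agree at the points of $\partial M$. Suppose that $(g,a,k)$ and $(\tilde g,\tilde a,\tilde k)$ have the same albedo operator, viewed as a map from functions of incoming vectors to functions of outgoing vectors. Then there is a diffeomorphism $\Psi$ fixing $\partial M$ such that $\Psi^*\tilde g=g$ and $(\Psi^*\tilde a,\Psi^*\tilde k)$ is gauge equivalent to $(a,k)$.*

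As in [SU1], the kernels are bounded. We do not treat the unbounded kernels that [CS, ST] allow when $n\geq3$.

### 1.4. Method

Under (NC), a geodesic $\gamma$ cuts the surface into two halves. We construct a solution of (5) consisting of a delta function on $\gamma$ and a remainder supported in one prescribed half. The construction is of Volterra type, so the size of $q$ does not matter.

We pair this solution with an adjoint solution of the same kind, attached to a geodesic that crosses $\gamma$ at $x$. The pairing is controlled by the data. It equals a multiple of $q-\tilde q$ at $x$, plus integrals of $q-\tilde q$ over a closed sector with vertex $x$. We may choose any of the four sectors, and on one of them a given strictly convex function is minimized at $x$. An exponential weight then absorbs the integrals.

Volterra transformation operators are classical in inverse scattering. For hyperbolic systems see Nizhnik and Tarasov [NT1]. These authors also published a note on inverse scattering for a one-velocity transport equation [NT2], which I have not been able to consult. Absorbing integral terms with a convex exponential weight is in the spirit of Bukhgeim and Klibanov [BK]. Theorem 2 is analogous to the cancellation of singularities at conjugate points found in [MSU].

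## 2. Geometry

In Sections 2–4 we assume (NC). Constants $C$ depend only on $(M,g)$ and the bound on the coefficients. They are independent of the parameter $\lambda\ge1$ until that parameter is fixed.

We use two published facts about non-trapping surfaces with strictly convex boundary: $M$ is contractible, and $M$ admits a smooth function with positive definite Hessian. See [PSUZ, Lemmas 2.1 and 2.2]; the second fact is due to [BGL]. Fix $\rho\in C^\infty(M)$ with
$$
\operatorname{Hess}\rho\ge2g,\qquad \rho\le0 .
$$
In the plane one can take $\rho=|x|^2-\text{const}$.

We also use standard consequences of strict convexity [PSU]. The length $\tau_\gamma$ is smooth on $\Gamma$ and tends to zero at tangential directions. Any two interior points are joined by a minimizing geodesic in $M^\circ$.

**Lemma 5.** *There are functions $\vartheta_\gamma:M^\circ\to(-\pi,\pi)$, $\gamma\in\Gamma$, smooth jointly in $\gamma$ and the point, with $d\vartheta_\gamma\ne0$ and the following properties.*

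*(a) The zero set of $\vartheta_\gamma$ is $\gamma((0,\tau_\gamma))$, and this arc is embedded.*

*(b) Along any geodesic in $M^\circ$, the derivative of $\vartheta_\gamma$ vanishes either identically or nowhere.*

*(c) For every $y\in M^\circ$,*
$$
\int_{S_yM}\int e^{-\lambda|\vartheta_\gamma(\exp_y sv)-\vartheta_\gamma(y)|}\,ds\,dv\le C\lambda^{-1/2},
$$
*where $s$ ranges over the maximal interval on which $\exp_y sv\in M^\circ$.*

*Proof.* Let $\xi_\vartheta$ be $\dot\gamma(0)$ rotated by the angle $\vartheta$, where $\vartheta$ ranges over the interval containing $0$ on which $\xi_\vartheta$ points strictly inward. Put $E(t,\vartheta)=\exp_{\gamma(0)}(t\xi_\vartheta)$ for $0<t<\tau_{\xi_\vartheta}$. Then
$$
E^*g=dt^2+J^2d\vartheta^2,
$$
where $J$ solves the scalar Jacobi equation with $J=0$ and $\partial_tJ=1$ at $t=0$. Curvature and lengths are bounded, so $|J|+|\partial_tJ|\le C$.

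Suppose that $J$ vanished at an interior time $t_2$. This zero is simple. The Jacobi solution with the same initial data at a small time $t_1>0$ would then vanish near $t_2$, contradicting (NC). Hence $J>0$, and $E$ is a local diffeomorphism into $M^\circ$.

The map $E$ is proper, since $E(t,\vartheta)$ approaches $\partial M$ when $(t,\vartheta)$ approaches the boundary of its domain. It is therefore a covering map. As $M^\circ$ is simply connected, $E$ is a diffeomorphism. Let $\vartheta_\gamma$ be the second component of $E^{-1}$. This gives (a), and joint smoothness follows from the inverse function theorem.

The level curves of $\vartheta_\gamma$ are geodesics. A geodesic tangent to one of them coincides with it up to orientation. This gives (b).

For (c), suppose that $v$ makes an angle $\alpha_0\notin\pi\mathbb Z$ with $\partial_t$. Along $\exp_y sv$ write $\dot t=\cos\alpha$ and $J\dot\vartheta=\sin\alpha$. By (b), $\sin\alpha$ never vanishes. The geodesic equation $\ddot t=J(\partial_tJ)\dot\vartheta^2$ thus becomes $\dot\alpha=-(\partial_tJ)\dot\vartheta$.

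Put $D=|\vartheta(s)-\vartheta(0)|$. Since $\vartheta$ is monotone, we have $|\alpha-\alpha_0|\le CD$ between $0$ and $s$, and the integral of $|\sin\alpha|$ over that interval is at most $CD$. Hence
$$
|s\sin\alpha_0|\le CD+C|s|D\le CD.
$$
The integrand in (c) is therefore at most $C(\lambda|s\sin\alpha_0|)^{-1/2}$. Integrating proves (c). ∎

Define the two halves of $M^\circ$ by
$$
H_\gamma^\sigma=\{y\in M^\circ:\sigma\vartheta_\gamma(y)\ge0\},\qquad\sigma=\pm1 .
$$
We say that $\gamma,\beta\in\Gamma$ *cross* if they meet transversally in $M^\circ$. By Lemma 5, they then have exactly one common interior point.

**Lemma 6.** *If $\gamma$ and $\beta$ cross at $x$, there are signs $\sigma,\sigma'$ such that*
$$
\rho(y)\ge\rho(x)+d(x,y)^2\qquad\text{for all }y\in H_\gamma^\sigma\cap H_\beta^{\sigma'} .
$$

*Proof.* The covectors $d\vartheta_\gamma,d\vartheta_\beta$ form a basis of $T_x^*M$. Choose the signs so that $d\rho_x$ is a nonnegative combination of $\sigma\,d\vartheta_\gamma$ and $\sigma'd\vartheta_\beta$.

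Let $y$ lie in the intersection, and write $y=\exp_x\xi$ with $|\xi|=d(x,y)$. Lemma 5(b) gives $\sigma\,d\vartheta_\gamma(\xi)\ge0$ and $\sigma'd\vartheta_\beta(\xi)\ge0$. Thus $d\rho(\xi)\ge0$, and Taylor's formula along the geodesic gives the claim. ∎

If $\gamma$ and $\beta$ cross at $x$, with velocities $v'$ and $v$ respectively, put
$$
\zeta(\gamma,\beta)=(x,v',v),\qquad p(\gamma,\beta)=|\sin\angle(v',v)|^{-1}.
$$
Otherwise put $p(\gamma,\beta)=0$, and read any product containing this factor as zero. The function $p$ is symmetric.

On the unit vectors based on a unit-speed curve $c$, the canonical symplectic form has density $|\sin\angle(v',\dot c)|\,dt\,dv'$. For $c=\partial M$ this density is $d\gamma$. The form is preserved by sliding along the geodesic flow. Hence, for fixed $\beta$, the substitution $\gamma=[\beta(t),v']$ satisfies
$$
d\gamma=|\sin\angle(v',\dot\beta(t))|\,dt\,dv'. \tag{6}
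$$
This local formula does not need (NC). Under (NC), the substitution parametrizes each geodesic crossing $\beta$ exactly once. So, for Borel $f$ that is bounded or nonnegative,
$$
\begin{aligned}
\int_\Gamma p(\gamma,\beta)f(\zeta(\gamma,\beta))\,d\gamma&=\int_0^{\tau_\beta}\!\!\int f(\beta(t),v',\dot\beta(t))\,dv'dt,\\
\int_\Gamma p(\gamma,\beta)f(\zeta(\gamma,\beta))\,d\beta&=Lf(\gamma).
\end{aligned}\tag{7}
$$

Let $T$ be the operator with kernel $p$:
$$
Th(\beta)=\int_\Gamma p(\gamma,\beta)h(\gamma)\,d\gamma=\int_0^{\tau_\beta}\!\!\int h([\beta(t),v'])\,dv'dt .
$$
Define $p_1=p$ and $p_{j+1}(\gamma,\cdot)=Tp_j(\gamma,\cdot)$, with values in $[0,\infty]$, and set
$$
P=1+p_1+p_2 .
$$
These kernels are symmetric. We also write $P$ for the operator with kernel $P$.

**Lemma 7.** *For all $\gamma,\beta\in\Gamma$ and $y\in M^\circ$,*
$$
\|P(\gamma,\cdot)\|_{3/2}\le C,\qquad p_3(\gamma,\beta)\le C, \tag{8}
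$$
$$
\int_\Gamma e^{-\lambda d(y,\gamma)^2}P(\gamma,\beta)\,d\gamma\le C\lambda^{-1/6}. \tag{9}
$$
*The operators $T$ and $P$ are bounded on every $L^r(\Gamma)$, $1\le r\le\infty$. They are also bounded from $L^1$ to $L^{3/2}$ and from $L^3$ to $L^\infty$.*

*Proof.* By (7),
$$
\int_\Gamma p(\gamma,\beta)^{3/2}d\beta=\tau_\gamma\int_0^{2\pi}|\sin\alpha|^{-1/2}d\alpha\le C .
$$
Minkowski's and Hölder's inequalities give $T:L^1\to L^{3/2}$ and $T:L^3\to L^\infty$. By Riesz–Thorin interpolation, $T:L^{3/2}\to L^3$. Hence $\|p_2(\gamma,\cdot)\|_3\le C$, and Hölder's inequality gives $p_3\le C$ everywhere. This proves (8). The remaining mapping properties follow from (8) and symmetry by the same inequalities and Schur's test.

We claim that
$$
|\{\gamma:d(y,\gamma)<\varepsilon\}|\le C\varepsilon .
$$
Embed $M$ in a closed surface. By strict convexity there is $\varepsilon_0>0$ such that no geodesic leaving $M$ returns within time $\varepsilon_0$. The map $(\gamma,t)\mapsto(\gamma(t),\dot\gamma(t))$ is then injective and measure preserving for $0<t<\tau_\gamma+\varepsilon_0$.

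If $d(y,\gamma)<\varepsilon<\varepsilon_0$, the extended geodesic spends time at least $\varepsilon$ in the ball $B(y,2\varepsilon)$. The unit vectors over this ball have measure at most $C\varepsilon^2$. This proves the claim for $\varepsilon<\varepsilon_0$, and for larger $\varepsilon$ it is trivial.

The claim gives $\int_\Gamma e^{-3\lambda d(y,\gamma)^2}d\gamma\le C\lambda^{-1/2}$. Now (9) follows from (8) and Hölder's inequality. ∎

## 3. Solutions supported on one side of a geodesic

In this section $q$ is any bounded Borel function on $S^2M$, and $Q$ is defined by (5). Fix $\gamma\in\Gamma$ and a sign $\sigma$, and put $\ell=\sigma\vartheta_\gamma$.

We invert $X$ by integrating along each geodesic from the end where $\ell$ is smaller. Define
$$
\chi(\beta;t,s)=\begin{cases}\mathbf 1_{\{s<t\}}&\text{if $\ell$ is nondecreasing along }\beta,\\ \mathbf 1_{\{s<t\}}-1&\text{if $\ell$ is strictly decreasing along }\beta,\end{cases}
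$$
$$
G\phi(\beta,t)=\int_0^{\tau_\beta}\chi(\beta;t,s)\,\phi(\beta,s)\,ds .
$$
By Lemma 5(b), the two cases are exhaustive. We have $XG\phi=\phi$, the function $G\phi$ vanishes at one end of each geodesic, and
$$
\chi(\beta;t,s)\ne0\quad\Longrightarrow\quad \ell(\beta(s))\le\ell(\beta(t)). \tag{10}
$$

**Lemma 8.** *The bound $\|(GQ)^j\|\le C2^{-j}$ holds on $L^1(SM)$, and on the bounded Borel functions on $SM^\circ$ with the supremum norm. The constant is independent of $\gamma$ and $\sigma$.*

*Proof.* In either space use the norm $\|\phi\|_\lambda=\|e^{-\lambda\ell}\phi\|$. The operator $Q$ commutes with the weight. By (10), $G$ has norm at most $\sup_\beta\tau_\beta$. Thus both are bounded uniformly in $\lambda$.

Put $m(y)=e^{-\lambda\ell(y)}\int|\phi(y,v)|\,dv$. By (10),
$$
e^{-\lambda\ell(y)}|QGQ\phi(y,v)|\le C\,Zm(y),
$$
where
$$
Zm(y)=\int_{S_yM}\int e^{-\lambda|\ell(\exp_ysv')-\ell(y)|}\,m(\exp_ysv')\,ds\,dv'.
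$$
Lemma 5(c) says that $Z1\le C\lambda^{-1/2}$. By (3),
$$
\int_MZm=\int_\Gamma\int_0^{\tau_\beta}\!\!\int_0^{\tau_\beta}e^{-\lambda|\ell(\beta(s))-\ell(\beta(t))|}m(\beta(s))\,ds\,dt\,d\beta=\int_Mm\,Z1 .
$$
So $Z$ has norm at most $C\lambda^{-1/2}$ both for the supremum norm and on $L^1(M)$. Hence $\|(GQ)^2\|_\lambda\le C\lambda^{-1/2}$.

Fix $\lambda$ so that this is at most $1/4$. Since $|\ell|<\pi$, the weighted and unweighted norms are equivalent, uniformly in $\gamma$ and $\sigma$. ∎

**Proposition 9.** *For each sign $\sigma$ there is a Borel function $r_\gamma^\sigma(z)$ of $(\gamma,z)\in\Gamma\times SM^\circ$ with the following properties.*

*(i) $r_\gamma^\sigma(y,v)=0$ unless $y\in H_\gamma^\sigma$.*

*(ii) $|r_\gamma^\sigma(z)|\le CP(\gamma,[z])$.*

*(iii) For every bounded Borel function $h$ on $\Gamma$, the function*
$$
U(z)=h([z])+\int_\Gamma r_\gamma^\sigma(z)h(\gamma)\,d\gamma
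$$
*is bounded, is Lipschitz along every geodesic, and solves $XU=QU$.*

*Proof.* If $\beta$ crosses $\gamma$, let $s_*$ be the time on $\beta$ at which it does so. Define
$$
r_1(\beta,t)=\chi(\beta;t,s_*)\,p(\gamma,\beta)\,q(\zeta(\gamma,\beta)),\qquad r_{j+1}=GQr_j .
$$
If $|\phi(z)|\le\Phi([z])$ for all $z$, then the double integral defining $GQ\phi(z)$ is bounded absolutely by $C\,T\Phi([z])$. So $r_2$ is well defined on every $\beta$ with $p_2(\gamma,\beta)<\infty$. On the remaining null set of geodesics we put $r_2=0$. Then
$$
|r_j(z)|\le Cp_j(\gamma,[z]),\qquad j=1,2,3 .
$$
By (8), $r_3$ is everywhere defined and bounded. Lemma 8 now gives $|r_j|\le C2^{-j}$ for $j\ge3$.

Set $r_\gamma^\sigma=\sum_{j\ge1}r_j$. This satisfies (ii). It is jointly Borel in $(\gamma,z)$, because each term is an iterated integral of jointly Borel functions.

Since $\ell(\beta(s_*))=0$, (10) shows that $r_1$ vanishes where $\ell<0$. By (10), $GQ$ preserves this property. This proves (i).

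For (iii), boundedness follows from (ii) and (8). Fix $\beta$ and $0<t_1<t_2<\tau_\beta$. For almost every $\gamma$ we have $p_2(\gamma,\beta)<\infty$. For these $\gamma$ the identity $r_\gamma^\sigma=r_1+GQr_\gamma^\sigma$ holds along $\beta$, so
$$
r_\gamma^\sigma(\beta,t_2)-r_\gamma^\sigma(\beta,t_1)=\mathbf 1_{\{t_1\le s_*<t_2\}}\,p(\gamma,\beta)\,q(\zeta(\gamma,\beta))+\int_{t_1}^{t_2}Qr_\gamma^\sigma(\beta,s)\,ds .
$$
Multiply by $h(\gamma)$ and integrate in $\gamma$. Apply (7) to the first term. Apply Fubini's theorem to the second, which is justified by (ii) and (8). The result is
$$
U(\beta,t_2)-U(\beta,t_1)=\int_{t_1}^{t_2}QU(\beta,s)\,ds .
$$
This proves (iii). ∎

## 4. Proof of Theorem 1

Choose bounded Borel representatives of $q$ and $\tilde q$, and put
$$
f=q-\tilde q,\qquad b=e^{I\tilde a-Ia}-1 .
$$
Steps 1–4 prove $\Delta\le C\delta$. Step 5 proves the reverse inequality.

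### Step 1. An integral inequality

Let $r^\sigma$ be given by Proposition 9 for $q$. Let $\tilde r^{\sigma'}$ be given by the same proposition for the kernel $(x,v',v)\mapsto-\tilde q(x,v,v')$. For bounded Borel $h,\eta$ on $\Gamma$, set
$$
U(z)=h([z])+\int r_\gamma^\sigma(z)h(\gamma)\,d\gamma,\qquad V(z)=\eta([z])+\int\tilde r_\beta^{\sigma'}(z)\eta(\beta)\,d\beta .
$$
Then $XU=QU$ and $XV=-\tilde Q^*V$, where $\tilde Q^*$ is the transpose of $\tilde Q$. For $0\le t\le\tau_\gamma$,
$$
|U(\gamma,t)-h(\gamma)|\le C(P|h|)(\gamma),\qquad |V(\gamma,t)-\eta(\gamma)|\le C(P|\eta|)(\gamma). \tag{11}
$$
In particular, $\|U_\pm\|_1\le C\|h\|_1$ and $\|V_\pm\|_\infty\le C\|\eta\|_\infty$.

The functional
$$
\Lambda(c_-,c_+)=\int_\Gamma\big(e^{I\tilde a}c_+V_+-c_-V_-\big)\,d\gamma
$$
on $L^1(\Gamma)^2$ has norm at most $C\|\eta\|_\infty$. It vanishes on $\tilde{\mathcal C}$. Indeed, if $\tilde u$ is a solution for the second medium and $\tilde U=e^{\tilde w}\tilde u$, then by (3),
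$$
\Lambda(\tilde u_-,\tilde u_+)=\int_{SM}X(\tilde UV)=\int_{SM}\big(V\tilde Q\tilde U-\tilde U\tilde Q^*V\big)=0 .
$$
Hence $|\Lambda(c)|\le C\delta\|c\|\,\|\eta\|_\infty$ for every $c\in\mathcal C$. Take $c=(U_-,e^{-Ia}U_+)$ and integrate $X(UV)$ in the same way. This gives
$$
\left|\int_\Gamma bU_+V_+\,d\gamma+\int_{S^2M}f(x,v',v)U(x,v')V(x,v)\right|\le C\delta\|h\|_1\|\eta\|_\infty . \tag{12}
$$

### Step 2. The attenuation

Let $0<\kappa<\|b\|_\infty$. There are sets $O\subset\Gamma$ of arbitrarily small positive measure on which $b$ has constant sign and $|b|>\kappa$. Take $h=\eta=\mathbf 1_O$.

By Lemma 7, $\|Ph\|_1\le C|O|$ and $\|Ph\|_\infty\le C|O|^{1/3}$. So (11) gives
$$
\int_\Gamma|U_+V_+-\mathbf 1_O|\,d\gamma\le C\int_\Gamma\big(h\,Ph+(Ph)^2\big)\,d\gamma\le C|O|^{4/3}.
$$
Put $h_1=h+Ph$. By (11) and (3), the second integral in (12) is at most
$$
C\int_\Gamma h_1\,Th_1\,d\gamma\le C\|h_1\|_1\|h_1\|_3\le C|O|^{4/3}
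$$
in absolute value. Thus $\kappa|O|\le C\delta|O|+C|O|^{4/3}$. Dividing by $|O|$ and letting $|O|\to0$ gives $\kappa\le C\delta$. Therefore
$$
\|Ia-I\tilde a\|_\infty\le C\|b\|_\infty\le C\delta . \tag{13}
$$
The first integral in (12) can now be moved to the right side. For all bounded $h,\eta$,
$$
\left|\int_{S^2M}f(x,v',v)U(x,v')V(x,v)\right|\le C\delta\|h\|_1\|\eta\|_\infty . \tag{14}
$$

### Step 3. The kernel of the pairing

Insert the definitions of $U$ and $V$. By (3) and (7), the integral in (14) equals $\iint B^{\sigma\sigma'}(\gamma,\beta)h(\gamma)\eta(\beta)\,d\gamma\,d\beta$, where
$$
B^{\sigma\sigma'}(\gamma,\beta)=p(\gamma,\beta)f(\zeta(\gamma,\beta))+B_1+B_2+B_3 \tag{15}
$$
and
$$
\begin{aligned}
B_1&=\int_0^{\tau_\gamma}\!\!\int f(\gamma(t),\dot\gamma(t),v)\,\tilde r_\beta^{\sigma'}(\gamma(t),v)\,dv\,dt,\\
B_2&=\int_0^{\tau_\beta}\!\!\int f(\beta(t),v',\dot\beta(t))\,r_\gamma^\sigma(\beta(t),v')\,dv'dt,\\
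B_3&=\int_{S^2M}f(y,v',v)\,r_\gamma^\sigma(y,v')\,\tilde r_\beta^{\sigma'}(y,v).
\end{aligned}
$$
The function $f$ is bounded, and $\int|r_\gamma^\sigma(z)|\,d\gamma$ and $\int|\tilde r_\beta^{\sigma'}(z)|\,d\beta$ are bounded uniformly in $z$. This justifies Fubini's theorem. It also shows that the integrals converge absolutely for almost every $(\gamma,\beta)$, and that all four terms lie in $L^1(\Gamma\times\Gamma)$.

For fixed $\eta$, (14) gives $|\int B^{\sigma\sigma'}(\gamma,\beta)\eta(\beta)\,d\beta|\le C\delta\|\eta\|_\infty$ for almost every $\gamma$. Let $\eta$ run through a countable dense subset of the unit ball of $C_0(\Gamma)$. We conclude that $B=\sum_{\sigma,\sigma'}|B^{\sigma\sigma'}|$ satisfies
$$
\int_\Gamma B(\gamma,\beta)\,d\beta\le C\delta\qquad\text{for almost every }\gamma. \tag{16}
$$

### Step 4. The weighted estimate

For a new parameter $\lambda\ge1$, put
$$
F=e^{\lambda\rho}|f|,\qquad n=LF,\qquad P_\lambda(\gamma;y,v)=e^{-\lambda d(y,\gamma)^2}P(\gamma,[y,v]).
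$$
The function $n$ is bounded.

Suppose that $\gamma$ and $\beta$ cross at $x$, and use (15) with the signs from Lemma 6. By Proposition 9(i), every base point $y$ contributing to $B_1$, $B_2$ or $B_3$ lies in $H_\gamma^\sigma\cap H_\beta^{\sigma'}$. At such points
$$
e^{\lambda\rho(x)}\le e^{\lambda\rho(y)}e^{-\lambda d(x,y)^2},\qquad d(x,y)\ge\max\{d(y,\gamma),d(y,\beta)\}.
$$
Multiply (15) by $e^{\lambda\rho(x)}\le1$ and use Proposition 9(ii). We obtain
$$
\begin{aligned}
p(\gamma,\beta)F(\zeta(\gamma,\beta))\le{}& B(\gamma,\beta)+C\int_0^{\tau_\gamma}\!\!\int F(\gamma(t),\dot\gamma(t),v)\,P_\lambda(\beta;\gamma(t),v)\,dv\,dt\\
&+C\int_0^{\tau_\beta}\!\!\int F(\beta(t),v',\dot\beta(t))\,P_\lambda(\gamma;\beta(t),v')\,dv'dt\\
&+C\int_{S^2M}F(y,v',v)\,P_\lambda(\gamma;y,v')\,P(\beta,[y,v]).
\end{aligned}\tag{17}
$$
The signs no longer appear. The inequality is trivial for pairs that do not cross, so it holds for almost every $(\gamma,\beta)$.

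Define
$$
R(\gamma)=\int_{S^2M}F(y,v',v)\,P_\lambda(\gamma;y,v'),
$$
and integrate (17) in $\beta$. The left side becomes $n(\gamma)$ by (7). The four terms on the right are estimated by (16), (9), (3) and (8), respectively. This gives
$$
n(\gamma)\le C\delta+C\lambda^{-1/6}n(\gamma)+CR(\gamma).
$$
For all sufficiently large $\lambda$ the middle term can be absorbed, so
$$
n\le C\delta+CR\quad\text{almost everywhere}, \tag{18}
$$
with $C$ independent of $\lambda$.

By (9) and (3), $\|R\|_1\le C\lambda^{-1/6}\|n\|_1$. Integrate (18) over $\Gamma$, and fix $\lambda$ large enough to absorb this term as well. The choice depends only on $(M,g,N)$, and it gives
$$
\|n\|_1\le C\delta .
$$
Together with (13), this already proves uniqueness.

To obtain the stated norm, use (3) and (8):
$$
R(\gamma)\le(Pn)(\gamma)\le C\|n\|_3\le C\|n\|_\infty^{2/3}\|n\|_1^{1/3}.
$$
Then (18) and Young's inequality give $\|n\|_\infty\le C\delta+\tfrac12\|n\|_\infty+C\|n\|_1$. Hence $\|n\|_\infty\le C\delta$. Since $e^{\lambda\rho}$ is bounded below, $\|L|f|\|_\infty\le C\delta$. With (13), this proves $\Delta\le C\delta$.

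### Step 5. The reverse inequality

Fix any one of the operators $G$ of Section 3. By Lemma 8, both $1-GQ$ and $1-G\tilde Q$ have inverses on $L^1(SM)$ of norm at most $C$.

Let $c=(U_-,e^{-Ia}U_+)\in\mathcal C$, where $U$ now denotes an arbitrary solution of (5). On almost every geodesic, $U-GQU$ is constant and equals either $U_-$ or $U_+$. Hence $\|U\|_1\le C\|c\|$. The function $U^\#(\gamma)=\sup_t|U(\gamma,t)|$ is at most $|U_-|+I|QU|$, so
$$
\|U^\#\|_{L^1(\Gamma)}\le C\|c\|. \tag{19}
$$
It follows that
$$
\|(\tilde Q-Q)U\|_1\le\int_\Gamma U^\#\,L|f|\,d\gamma\le C\Delta\|c\| .
$$

Set $W=(1-G\tilde Q)^{-1}G(\tilde Q-Q)U$. Then
$$
W=G\big(\tilde QW+(\tilde Q-Q)U\big).
$$
Thus $X(U+W)=\tilde Q(U+W)$ and $\|W_\pm\|_1\le\|XW\|_1\le C\Delta\|c\|$. The pair
$$
\big(U_-+W_-,\ e^{-I\tilde a}(U_++W_+)\big)
$$
belongs to $\tilde{\mathcal C}$ and lies within $C\Delta\|c\|$ of $c$. Hence $\delta\le C\Delta$. ∎

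## 5. Proof of Theorem 2

Let $\gamma_0$ have conjugate times $0<t_1<t_2<\tau_{\gamma_0}$. Rotate its velocity at time $t_1$ by a small angle $\varepsilon\ne0$. For $t$ near $t_2$, the signed distance of the new geodesic from the corresponding arc of $\gamma_0$ is $\varepsilon j(t)+O(\varepsilon^2)$ in $C^1$. Here $j$ is a scalar Jacobi field with a simple zero at $t_2$.

The new geodesic $\beta_0$ therefore meets $\gamma_0$ transversally at $\gamma_0(t_1)$, and again near $\gamma_0(t_2)$. For small $\varepsilon$ we have $\beta_0\neq\gamma_0$, since $\gamma_0$ passes through $\gamma_0(t_1)$ only finitely many times. The two crossings define distinct points of $S^2M$, since $t\mapsto(\gamma_0(t),\dot\gamma_0(t))$ is injective.

Transversal intersections persist and depend smoothly on the two geodesics. Hence there are disjoint neighborhoods $\Gamma'$ of $\gamma_0$ and $\Gamma''$ of $\beta_0$, and disjoint open sets
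$$
O_1,O_2\subset\{(x,v',v):x\in M^\circ,\ v\ne\pm v'\},
$$
each mapped diffeomorphically onto $\Gamma'\times\Gamma''$ by $(x,v',v)\mapsto([x,v'],[x,v])$.

Choose a nonzero $\Phi\ge0$ in $C_c^\infty(\Gamma'\times\Gamma'')$. For $i=1,2$, put
$$
q_i(x,v',v)=|\sin\angle(v',v)|\,\Phi([x,v'],[x,v])\quad\text{on }O_i,
$$
and $q_i=0$ elsewhere. Define $k_i$ from $a$ and $q_i$ by (4). Since $w$ is smooth over $M^\circ$, these kernels are smooth and nonnegative. They can be made arbitrarily small by scaling $\Phi$. As $q_1\ne q_2$, the two media are not gauge equivalent.

Consider $XU=Q_iU$ with $U_-=h\in L^1(\Gamma)$. The function $Q_iU$ vanishes on geodesics outside $\Gamma''$, so $U(\gamma,t)=h(\gamma)$ on those geodesics. Moreover, $Q_iU$ depends only on the values of $U$ on geodesics in $\Gamma'$, and $\Gamma'$ is disjoint from $\Gamma''$. Thus $U$ exists, is unique, and is found by one integration. By (6),
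$$
U_+(\beta)=h(\beta)+\int_{\Gamma'}\Phi(\gamma,\beta)h(\gamma)\,d\gamma .
$$
This does not depend on $i$. The two albedo operators $h\mapsto e^{-Ia}U_+$ therefore coincide. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 3.** By Theorem 1, $Ia=I\tilde a$ and $q=\tilde q$.

For part 1, the X-ray transform is injective on $L^2$ functions of $x$. This is classical in the plane; for simple surfaces see [Mu, SU2]. Thus $a=\tilde a$, so $w=\tilde w$ and $k=\tilde k$.

For part 2 we argue as in [ST]. Interchanging $v$ and $v'$ in (2) shows that $\psi(x,v)=\psi(x,v')$ almost everywhere. Thus $k=\tilde k$, and $a-\tilde a=X\psi$ is odd in $v$. If it is also even, it vanishes. ∎

**Proof of Corollary 4.** Let $\mathcal S(\gamma)=(\gamma(\tau_\gamma),\dot\gamma(\tau_\gamma))$ be the scattering relation. It is a measure-preserving diffeomorphism from incoming to outgoing vectors. The hypothesis is that
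$$
(\mathcal Ah)\circ\mathcal S^{-1}=(\tilde{\mathcal A}h)\circ\tilde{\mathcal S}^{-1}\qquad\text{for all }h\in L^1(\Gamma).
$$
We have $\mathcal Ah=e^{-Ia}(h+I(QU))$ and $|I(QU)|\le C\,TU^\#$. By (19) and Lemma 7, the operator $\mathcal A-e^{-Ia}$ is bounded from $L^1$ to $L^{3/2}$. The same holds for the second medium. Hence, with a constant $C'$ independent of $h$,
$$
\big\|(e^{-Ia}h)\circ\mathcal S^{-1}-(e^{-\tilde I\tilde a}h)\circ\tilde{\mathcal S}^{-1}\big\|_{3/2}\le C'\|h\|_1,
$$
where $\tilde I$ is the ray transform of $\tilde g$.

Suppose that $\mathcal S(\gamma)\ne\tilde{\mathcal S}(\gamma)$ for some $\gamma$. Take $h=\mathbf 1_O$, where $O$ is a small neighborhood of $\gamma$. The two terms on the left have disjoint supports, so $|O|^{2/3}\le C''|O|$. This fails as $|O|\to0$. Hence $\mathcal S=\tilde{\mathcal S}$.

For distinct $x,y\in\partial M$, the gradient of $d_g(x,\cdot)$ at $y$ is the exit vector of the unique geodesic from $x$ to $y$. This vector is determined by $\mathcal S$. Integrating along the boundary from $x$ shows that $g$ and $\tilde g$ have the same boundary distance function.

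By the theorem of Pestov and Uhlmann [PU], two simple metrics on a surface with the same boundary distance function are related by a diffeomorphism fixing the boundary. So $\Psi^*\tilde g=g$ for such a diffeomorphism $\Psi$. Since the metrics agree at boundary points, $d\Psi$ is the identity there. The media $(a,k)$ and $(\Psi^*\tilde a,\Psi^*\tilde k)$ thus have the same albedo operator on $(M,g)$, and Theorem 1 applies. ∎
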